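\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\title[Tensor powers and the weak expectation property]{A non-nuclear $C^*$-algebra whose tensor powers have the weak expectation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46L06, 46L07, 46L54, 60B20}

\keywords{weak expectation property, tensor product, nuclearity, random matrix}


\begin{abstract}
We construct a simple unital separable non-nuclear $C^*$-algebra $\mathcal D$ which has the weak expectation property and satisfies
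$$\mathcal D \simeq \mathcal D^{\rm op} \simeq \mathcal D \otimes_{\min} \mathcal D.$$
Hence a minimal tensor product can have the weak expectation property although none of its factors is nuclear. This contrasts with Ozawa's theorem on $B(\ell_2) \otimes_{\min} B(\ell_2)$, and it shows that Roydor's dichotomy for the local lifting property of tensor products does not extend to the weak expectation property.

The main tool is a norm estimate for polynomials in tensor products of Gaussian random matrices, where all tensor factors carry the same matrices or their transposes.
\end{abstract}

\maketitle

\section{Introduction}

A $C^*$-algebra is nuclear if its algebraic tensor product with every other $C^*$-algebra has only one $C^*$-norm. Kirchberg \cite{K1,K2} showed that two weaker properties arise when the other algebra is fixed. A $C^*$-algebra $\mathcal A$ has Lance's weak expectation property (WEP) \cite{L} if and only if
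$$\mathcal A \otimes_{\min} C^*(\mathbb F_\infty) = \mathcal A \otimes_{\max} C^*(\mathbb F_\infty),$$
and it has the local lifting property (LLP) if and only if the same equality holds with $B(\ell_2)$ in place of $C^*(\mathbb F_\infty)$. Both properties survive tensoring with a nuclear $C^*$-algebra. We are concerned with tensor products that have no nuclear factor.

For the LLP, such products are now understood. Roydor \cite[Theorem D]{R} proved that a $C^*$-tensor product of two unital separable $C^*$-algebras has the LLP if and only if one factor is nuclear and the other has the LLP. The known results on the WEP point in the same direction. Ozawa \cite{O1} proved that $B(\ell_2) \otimes_{\min} B(\ell_2)$ fails the WEP, and Roydor \cite[Theorem F]{R} proved that the maximal tensor product of any two non-nuclear von Neumann algebras fails it. This leaves the following question. If $\mathcal A \otimes_{\min} \mathcal B$ has the WEP, must $\mathcal A$ or $\mathcal B$ be nuclear? In particular, is $\mathcal A$ nuclear as soon as $\mathcal A \otimes_{\min} \mathcal A^{\rm op}$ has the WEP?

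We show that the answer is negative, even if arbitrarily many factors are allowed. We construct a unital separable non-nuclear $C^*$-algebra $\mathcal A \simeq \mathcal A^{\rm op}$ such that
$$\mathcal A \otimes_{\min} \cdots \otimes_{\min} \mathcal A$$
has the WEP for every number of factors (Theorem \ref{main}). From it we obtain a simple non-nuclear $C^*$-algebra with the WEP which is isomorphic to its opposite and to its minimal tensor square (Corollary \ref{simple}). To our knowledge, no minimal tensor product of two non-nuclear $C^*$-algebras was previously known to have the WEP.

The algebra $\mathcal A$ is generated by a sequence of Gaussian random matrices, like the extension of Haagerup and Thorbj{\o}rnsen \cite{HT}. To describe its tensor powers, we need the norms of polynomials in
$$X_i^{\varepsilon_1} \otimes 1 \otimes \cdots \otimes 1, \quad \ldots, \quad 1 \otimes \cdots \otimes 1 \otimes X_i^{\varepsilon_k},$$
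where $X_i^+=X_i$ and $X_i^-$ is its transpose. When the tensor factors carry {\em independent} matrices, this is the model that Hayes \cite{Hay} introduced for the Peterson--Thom conjecture. Its strong convergence was proved by Belinschi and Capitaine \cite{BeC}, and further proofs and extensions are in \cite{BC2,MS,Pa,CGH}. Bordenave and Collins \cite{BC1} treated the case in which one random unitary acts on all tensor factors simultaneously. In a tensor power of $\mathcal A$, the {\em same} matrices act on each factor separately, and the norms are no longer bounded by those in the minimal tensor product of the limits. We prove that it is enough to take into account, in addition, the left and right actions of a semicircular system on its Fock space (Theorem \ref{norm}).

The proof is a moment computation. In Section 3, we sort the pairings in the Wick formula according to their skeletons. This is a variant of the reduction of a map on a surface to its scheme \cite{CMS}, refined so that it respects the order in which the factors of a power are multiplied. In Section 4, we show that the sum over all pairings with a given skeleton is a matrix coefficient of a product of operators whose norms we know. The $C^*$-algebras are constructed in Section 5.

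\section{Preliminaries}

Representations of unital $C^*$-algebras are assumed to be unital. An unadorned tensor product of $C^*$-algebras is the minimal one, and $\tr$ is the normalized trace on a matrix algebra.

A unital $C^*$-algebra $\mathcal E \subset B(H)$ has the {\em WEP} if the inclusion $\mathcal E \subset \mathcal E^{**}$ extends to a unital completely positive map on $B(H)$. In particular, $B(H)$ has the WEP. We use Kirchberg's tensor characterization stated in the introduction \cite[Section 13.2]{BO}. It shows that the WEP passes to matrix algebras over $\mathcal E$ and to closures of increasing unions.

We also use the following standard facts on exactness \cite{BO,P}. Nuclear $C^*$-algebras are exact, and exactness passes to subalgebras, finite direct sums and minimal tensor products. An exact $C^*$-algebra with the WEP is nuclear. If $E$ is a finite dimensional subspace of an exact $C^*$-algebra and $\delta>0$, then there is an injective linear map $u : E \to M_m$, for some $m$, with $\|u\|_{cb} \le 1$ and $\|u^{-1}\|_{cb} \le 1+\delta$.

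\begin{lem}\label{criterion}
Let $\mathcal E \subset B(H)$ be a unital $C^*$-subalgebra. Suppose that every factor representation $\pi$ of $\mathcal E$ extends to a unital completely positive map $\Phi : B(H) \to \pi(\mathcal E)''$. Then $\mathcal E$ has the WEP.
\end{lem}

\begin{proof}
An irreducible representation of $\mathcal E \otimes_{\max} C^*(\mathbb F_\infty)$ is the product $\pi \cdot \sigma$ of two commuting representations, and $\pi$ is a factor representation. The map $\Phi \cdot \sigma$ is unital completely positive on
$$B(H) \otimes_{\max} C^*(\mathbb F_\infty) = B(H) \otimes_{\min} C^*(\mathbb F_\infty).$$
Hence $\pi \cdot \sigma$ is contractive for the minimal norm.
\end{proof}

Fix an integer $d \ge 2$. Let $\mathcal F$ be the full Fock space over $\mathbb C^d$. It has an orthonormal basis $\{e_w\}$ indexed by the words in $1,\ldots,d$, and $\Omega$ is the vector of the empty word. We put
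$$\ell_i e_w = e_{iw}, \qquad r_i e_w = e_{wi}, \qquad s_i = \ell_i+\ell_i^*, \qquad t_i = r_i+r_i^*,$$
and
$$\mathcal S = C^*(1,s_1,\ldots,s_d), \qquad \mathcal M = \mathcal S'', \qquad \mathcal C = C^*(\mathcal S, t_1,\ldots,t_d).$$
We refer to \cite{VDN,MSp} for the following facts. The algebra $\mathcal M$ is the free group factor $L(\mathbb F_d)$, its trace is $\tau = \langle\, \cdot\, \Omega,\Omega \rangle$, and its commutant is generated by the $t_i$. The moment $\tau(s_{i_1} \cdots s_{i_n})$ is the number of non-crossing pairings of $\{1,\ldots,n\}$ which join only equal letters. Reversal of words is a unitary which interchanges $s_i$ and $t_i$, and
\begin{equation}\label{reverse}
t_{i_1} \cdots t_{i_n} \Omega = s_{i_n} \cdots s_{i_1} \Omega .
\end{equation}

The next two lemmas are known, and we include their short proofs. The first is the Fock space form of a theorem of Akemann and Ostrand \cite{AO}. We write $\mathcal K$ for the compact operators on $\mathcal F$.

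\begin{lem}\label{AO}
The $C^*$-algebra $\mathcal C$ is exact and irreducible. There is a surjective $*$-homomorphism $\mathcal S \otimes \mathcal S \to \mathcal C / (\mathcal C \cap \mathcal K)$ which maps $s_i \otimes 1$ and $1 \otimes s_i$ to the classes of $s_i$ and $t_i$.
\end{lem}

\begin{proof}
We have $\mathcal C' = \mathcal M' \cap \mathcal M = \mathbb C 1$. Let $p_\Omega$ be the projection onto $\mathbb C \Omega$. Then
$$\sum_i \ell_i \ell_i^* = \sum_i r_i r_i^* = 1-p_\Omega, \qquad [\ell_i,r_j]=0, \qquad [\ell_i^*,r_j]=\delta_{i,j}p_\Omega .$$
Hence the $C^*$-algebra $\mathcal T$ generated by all $\ell_i$ and $r_i$ contains $\mathcal K$, and $\mathcal T/\mathcal K$ is generated by two commuting copies of the nuclear Cuntz algebra $\mathcal O_d$. Thus $\mathcal T/\mathcal K$ is a quotient of $\mathcal O_d \otimes \mathcal O_d$. It follows that $\mathcal T$ is nuclear, so $\mathcal C$ is exact. The required map is the composition $\mathcal S \otimes \mathcal S \to \mathcal O_d \otimes \mathcal O_d \to \mathcal T/\mathcal K$.
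\end{proof}

The second lemma goes back to Haagerup's approximation by radial multipliers \cite{Ha}; see \cite{HR} for the Fock space version.

\begin{lem}\label{multiplier}
There are normal unital finite rank maps $T_n : \mathcal M \to \mathcal S$ such that $\|T_n\|_{cb} \to 1$ and $\|T_n(y)-y\| \to 0$ for every polynomial $y$ in $s_1,\ldots,s_d$.
\end{lem}

\begin{proof}
The polynomials in $s_1,\ldots,s_d$ are spanned by the Wick words
$$W(i_1 \cdots i_m) = \sum_{j=0}^m \ell_{i_1} \cdots \ell_{i_j} \ell_{i_{j+1}}^* \cdots \ell_{i_m}^*.$$
For $0<\theta<1$, second quantization gives a normal unital completely positive map $\Gamma_\theta$ on $\mathcal M$ with $\Gamma_\theta(W(w)) = \theta^{|w|} W(w)$ \cite[Theorem 2.11]{BKS}.

Let $\ell_u e_w = e_{uw}$ and $\Delta(y) = y - \sum_i r_i y r_i^*$. Then $\Delta(\ell_u \ell_v^*) = \ell_u p_\Omega \ell_v^*$. Define a normal map on $B(\mathcal F)$ by
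$$E_m(y) = \sum_{|u|+|v|=m} \langle \Delta(y) e_v, e_u \rangle\, \ell_u \ell_v^*.$$
Each row $(\ell_u)_{|u|=j}$ is a contraction, so $\|E_m\|_{cb} \le 2(m+1)$. The map $E_m$ fixes the Wick words of length $m$ and annihilates the others. By normality, $E_m(\mathcal M) \subset \mathcal S$ and $\Gamma_\theta = \sum_m \theta^m E_m$ on $\mathcal M$. This series converges in the completely bounded norm. We take $\theta_n \to 1$ and let $T_n$ be a sufficiently long partial sum of the series for $\Gamma_{\theta_n}$.
\end{proof}

Let $\mathcal P_k$ be the $k$-th algebraic tensor power of the $*$-algebra of noncommutative polynomials in self-adjoint variables $x_1,\ldots,x_d$. We denote the copy of $x_i$ in the $\alpha$-th factor by $x_i^{(\alpha)}$. By a {\em matching}, we mean a partition $\mu$ of $\{1,\ldots,k\}$ into singletons and pairs. It defines a representation $\pi_\mu$ of $\mathcal P_k$ on a tensor product of copies of $\mathcal F$, one for each block:
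\begin{enumerate}
\item[(i)] for a singleton $\{\alpha\}$, the element $x_i^{(\alpha)}$ acts by $s_i$ on the copy of this block;
\item[(ii)] for a pair $\{\alpha<\beta\}$, the elements $x_i^{(\alpha)}$ and $x_i^{(\beta)}$ act by $s_i$ and $t_i$ on the copy of this block.
\end{enumerate}
Interchanging $s$ and $t$ on some of the copies does not change the unitary equivalence class of $\pi_\mu$. We keep the notation $\pi_\mu$ for its matrix amplifications. Let $\mathcal Q_k$ be the completion of $\mathcal P_k$ in the norm
$$\|P\|_* = \max_\mu \|\pi_\mu(P)\|.$$
If $\mu$ has $g$ pairs and $f$ singletons, then $\pi_\mu(\mathcal Q_k) = \mathcal C^{\otimes g} \otimes \mathcal S^{\otimes f}$. Since $\mathcal Q_k$ embeds in the direct sum of these algebras, it is exact.

Finally, let $X^N = (X_1^N,\ldots,X_d^N)$ be independent $N \times N$ GUE matrices whose entries have variance $1/N$. We define the tuples for all $N$ on one probability space. Almost surely,
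\begin{equation}\label{weak}
\lim_{N \to \infty} \tr\, P(X^N) = \tau(P(s_1,\ldots,s_d)) \qquad \text{for all } P \in \mathcal P_1
\end{equation}
\cite[Theorem 5.4.2]{AGZ}. We put $X_i^{N,+} = X_i^N$ and let $X_i^{N,-}$ be its transpose. For $\varepsilon \in \{+,-\}^k$ and $P \in M_m \otimes \mathcal P_k$, we write
$$P(X^{N,\varepsilon}) \in M_m \otimes M_N^{\otimes k}$$
for the matrix obtained by substituting $X_i^{N,\varepsilon_\alpha}$, placed in the $\alpha$-th factor, for $x_i^{(\alpha)}$.

\section{Skeletons of pairings}

In this section, $(V,<)$ is a finite totally ordered set whose elements are called {\em sites}. It is partitioned into $k$ subsets, called {\em lines}, and each line has a sign. The {\em reading order} of a line is $<$ if its sign is $+$ and the reverse of $<$ if its sign is $-$.

A {\em pairing} $\fm$ is a set of disjoint two-element subsets of $V$. We write $|\fm|$ for the number of its pairs and $\supp \fm$ for their union, and we regard $\fm$ as an involution of $\supp \fm$. For $u \in \supp \fm$, let $u^+$ be the next site of $\supp \fm$ on the line of $u$ in the reading order, if there is one. Let $\gamma$ be the permutation of $\supp \fm$ which maps $u$ to $u^+$ and maps the last site on each line to the first. We put
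$$h(\fm) = |\fm| + \#\{\text{lines meeting } \supp \fm\} - \#\{\text{cycles of } \fm\gamma\}.$$

We need the following notions.
\begin{enumerate}
\item[(i)] The pairing $\fm$ is {\em reduced} if it has no pair of the form $\{u,u^+\}$.
\item[(ii)] A site $u \in \supp \fm$ is {\em linked} if $u^+$ and $\fm(u^+)^+$ exist and $\fm(u^+)^+ = \fm(u)$.
\item[(iii)] A linked site $u$ is {\em straight} if either the lines of $u$ and $\fm(u)$ have opposite signs, or
$$u<\fm(u) \quad \Longleftrightarrow \quad u^+<\fm(u^+).$$
\item[(iv)] A pair of $\fm$ is {\em redundant} if both of its sites are straight.
\item[(v)] A {\em skeleton} is a reduced pairing without redundant pairs.
\end{enumerate}

\begin{prop}\label{size}
Every skeleton $\fm$ satisfies $|\fm| \le 12\, h(\fm)$.
\end{prop}

\begin{proof}
Let $k'$ be the number of lines meeting $\supp \fm$. Summing over the cycles $c$ of $\fm\gamma$, we have
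$$\sum_c (|c|-2) = 2h(\fm)-2k'.$$
Call a cycle {\em rooted} if it contains the last site of $\supp \fm$ on some line. There are at most $k'$ rooted cycles, and each satisfies $|c| \le 3(|c|-2)+4$. A cycle which is not rooted has length at least two, because $\fm$ is reduced. If its length is two, then both of its sites are linked. Otherwise $|c| \le 3(|c|-2)$. Hence the number of sites of $\supp \fm$ which are not linked is at most
$$3(2h(\fm)-2k')+4k' \le 6h(\fm).$$

Consider a maximal run $u_1,\ldots,u_n$ of linked sites, where $u_{j+1}=u_j^+$. It is followed by a site $u_{n+1}$ which is not linked, so there are at most $6h(\fm)$ runs. The sites $\fm(u_1),\ldots,\fm(u_{n+1})$ lie on one line in decreasing reading order. If this line and the line of $u_1$ have opposite signs, then all sites of the run are straight. If the signs agree, then the sequences $(u_j)$ and $(\fm(u_j))$ are monotone for $<$ in opposite directions. The truth value of $u_j<\fm(u_j)$ then changes at most once, so at most one site of the run is not straight.

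Thus at most $12h(\fm)$ sites of $\supp \fm$ are not straight. Every pair of a skeleton contains one of them.
\end{proof}

Let $\fm$ be reduced. Removing $\supp \fm$ cuts each line into intervals, possibly empty, which we call {\em segments}. We denote the segment between $u$ and $u^+$ by $S(u)$. If $u$ is straight, then $v=\fm(u^+)$ is a straight site different from $u$, and $\fm(v^+)=u$. In this case we call $S(u) \cup S(v)$ a {\em double cell}. We order it by reading first $S(u)$ and then $S(v)$. Interchanging $u$ and $v$ rotates this order cyclically, which does not affect crossings. Each remaining segment, in its reading order, is a {\em single cell}.

The reason for condition (iii) is the following property.

\begin{lem}\label{separate}
If the two segments of a double cell lie on lines of the same sign, then they lie on opposite sides, for the order $<$, of some site of $\supp \fm$.
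\end{lem}

\begin{proof}
Let $u$ and $v$ be as above, so that $\fm(u)=v^+$ and $\fm(u^+)=v$. After interchanging them if necessary, we have $u<v^+$ and $u^+<v$. If the sign is $+$, then $S(u)<u^+<v<S(v)$. If it is $-$, then $S(u)<u<v^+<S(v)$.
\end{proof}

We say that a pairing $\fp \supset \fm$ is a {\em planar extension} of $\fm$ if each pair of $\fp \setminus \fm$ lies in one cell of $\fm$, and no two pairs in the same cell cross.

\begin{prop}\label{decomposition}
Every pairing $\fp$ is a planar extension of exactly one skeleton $\fm$. Moreover, $h(\fp)=h(\fm)$.
\end{prop}

\begin{proof}
First, we show that $\fp$ contains exactly one reduced pairing $\fp^\circ$ such that each remaining pair lies in one segment of $\fp^\circ$ and no two remaining pairs in a segment cross. Call a pair $\{u,v\} \in \fp$ {\em inessential} if $u$ and $v$ are on one line and $\fp$ restricts to a non-crossing pairing of the sites of $\supp \fp$ between them on that line. Let $\fp^\circ$ consist of the other pairs. Every pair nested in an inessential pair is inessential, and inessential pairs do not cross. Hence the inessential pairs lie in the segments of $\fp^\circ$ as required. A pair of consecutive sites of $\supp \fp^\circ$ would then be inessential, so $\fp^\circ$ is reduced.

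Suppose that $\fn \subset \fp$ has the same properties. All pairs of $\fp \setminus \fn$ are inessential. If a pair of $\fn$ were inessential, then an innermost pair of $\fn$ nested in it, possibly the pair itself, would show that $\fn$ is not reduced. Hence $\fn=\fp^\circ$.

We can pass from $\fp$ to $\fp^\circ$ by repeatedly deleting a pair of the form $\{u,u^+\}$. Such a deletion removes one pair and one cycle, or, if it empties the line, one pair, one line and two cycles. Therefore $h(\fp)=h(\fp^\circ)$.

Next, we examine the deletion of a redundant pair $\{u,v\}$ from a reduced pairing $\fn$. Put $\fn' = \fn \setminus \{\{u,v\}\}$, $a=\fn(v^+)$ and $b=\fn(u^+)$. In $\fn$, we have the consecutive sites
$$a,\ u,\ u^+ \qquad \text{and} \qquad b,\ v,\ v^+,$$
and the pairs $\{a,v^+\}$, $\{u,v\}$, $\{u^+,b\}$. The sites $a$ and $b$ are distinct and straight. Since $\fn$ is reduced, none of $a,b,u^+,v^+$ is $u$ or $v$. In $\fn'$, the successors of $a$ and $b$ become $u^+$ and $v^+$, and no other successor changes. From this description we read off the following.
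\begin{enumerate}
\item[(a)] The pairing $\fn'$ is reduced, and $a$ and $b$ are still straight. Any other site of $\supp \fn'$ is straight for $\fn'$ if and only if it is straight for $\fn$.
\item[(b)] The two cycles $(a\ v)$ and $(u\ b)$ are replaced by the one cycle $(a\ b)$, so $h(\fn')=h(\fn)$.
\item[(c)] The double cells $S(a) \cup S(v)$ and $S(u) \cup S(b)$ merge with $u$ and $v$ into the double cell which reads
$$S(a),\ u,\ S(u),\ S(b),\ v,\ S(v).$$
The other cells do not change. Hence the planar extensions of $\fn$ are exactly the planar extensions of $\fn'$ which contain $\{u,v\}$.
\end{enumerate}
This step can be reversed. Suppose that $\fn'$ is reduced and that we add a pair $\{u,v\}$ with one site in each segment of a double cell. The new pairing is reduced, and $u$ and $v$ are linked. If the two lines have the same sign, then the truth values of
$$a<v^+, \qquad u<v, \qquad u^+<b$$
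change at most once, as in the proof of Proposition \ref{size}. The first and the last agree because $a$ is straight for $\fn'$. Hence all three agree. In either case the new pair is redundant.

Now delete the redundant pairs of $\fp^\circ$ one at a time. By (a), we arrive at a skeleton $\fm$, which consists of the non-redundant pairs of $\fp^\circ$. By (b) and (c), $h(\fm)=h(\fp)$ and $\fp$ is a planar extension of $\fm$.

Conversely, let $\fp$ be a planar extension of a skeleton $\fm'$. Add to $\fm'$, one at a time, the pairs of $\fp$ which join two different segments. Each addition is the reverse of a deletion as above. We arrive at a reduced pairing with the properties that characterize $\fp^\circ$, and by (a) its non-redundant pairs are those of $\fm'$. Hence $\fm'=\fm$.
\end{proof}

\section{A norm estimate for tensor powers of random matrices}

Let $\varepsilon \in \{+,-\}^k$. We say that a matching is {\em compatible} with $\varepsilon$ if $\varepsilon_\alpha \ne \varepsilon_\beta$ for each of its pairs $\{\alpha,\beta\}$. For $P \in M_m \otimes \mathcal P_k$, we put
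$$\|P\|_\varepsilon = \max \{ \|\pi_\mu(P)\| : \mu \text{ is compatible with } \varepsilon \}.$$

\begin{prop}\label{moment}
Suppose that $P \in M_m \otimes \mathcal P_k$ and $R>\|P\|_\varepsilon$. There is a constant $C$ such that
$$\big| \mathbb E \tr \big( P(X^{N,\varepsilon})^q \big) \big| \le 2R^q$$
for all positive integers $q$ and $N$ with $2Cq^2 \le N^{1/12}$.
\end{prop}

\begin{proof}
Write $P=\sum_w a_w \otimes w$, where $a_w \in M_m$ and $w=w^{(1)} \otimes \cdots \otimes w^{(k)}$ runs over finitely many monomials. Choose $L \ge 1$ so that every $w^{(\alpha)}$ has length at most $L$. Put
$$K = \max \Big\{ R,\ 2^{kL} \sum_w \|a_w\| \Big\}.$$
We apply Section 3 to the lexicographically ordered set
$$V=\{1,\ldots,q\} \times \{1,\ldots,k\} \times \{1,\ldots,L\}.$$
The site $(j,\alpha,l)$ belongs to the $\alpha$-th line, whose sign is $\varepsilon_\alpha$. We call $j$ its {\em time}.

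A sequence $\mathbf w=(w_1,\ldots,w_q)$ of monomials {\em occupies} the site $(j,\alpha,l)$ if $w_j^{(\alpha)}$ has an $l$-th letter, and we write that letter at this site. Transposition reverses products and preserves the trace. Hence the trace of $(w_1 \cdots w_q)(X^{N,\varepsilon})$ is the product, over all lines, of the traces of the words in $X_1^N,\ldots,X_d^N$ obtained by following the reading orders. By the Wick formula for products of traces \cite[Chapters 1 and 5]{MSp},
$$\mathbb E \tr \big( P(X^{N,\varepsilon})^q \big) = \sum_{\mathbf w} \tr(a_{w_1} \cdots a_{w_q}) \sum_{\fp} N^{-h(\fp)}.$$
Here $\fp$ runs over the pairings whose support is the set of occupied sites and which join only equal letters. Indeed, each pair and each non-empty normalized trace contributes a factor $N^{-1}$, and each cycle of $\fp\gamma$ contributes one free index.

We sort the pairings $\fp$ by their skeletons, using Proposition \ref{decomposition}. This gives
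\begin{equation}\label{expansion}
\mathbb E \tr \big( P(X^{N,\varepsilon})^q \big) = \sum_{\fm} N^{-h(\fm)} \sum_{c : \fm \to \{1,\ldots,d\}} \Lambda(\fm,c),
\end{equation}
where $\fm$ runs over the skeletons in $V$ and
$$\Lambda(\fm,c) = \sum_{\mathbf w} \tr(a_{w_1} \cdots a_{w_q}) \prod_{\text{cells } G \text{ of } \fm} \tau(s_{G,\mathbf w}).$$
The last sum is over those $\mathbf w$ which write the letter $c(e)$ at both sites of every pair $e \in \fm$. The operator $s_{G,\mathbf w}$ is the word in $s_1,\ldots,s_d$ that $\mathbf w$ writes in the ordered cell $G$. Note that the restriction on $\mathbf w$ is a separate condition on each $w_j$. It is void if no site of $\supp \fm$ has time $j$, in which case we call $j$ {\em ordinary}.

Fix $\fm$ and $c$. Let $\mathcal H$ be the tensor product of copies of $\mathcal F$, one for each cell, and let $\varphi$ be its vacuum state. To a letter $i$ written at a site of a cell, we assign the operator $s_i$ on the copy of that cell if the line of the site has sign $+$, and the operator $t_i$ on that copy if the sign is $-$. To a letter written at a site of $\supp \fm$, we assign the identity. Let $y(\mathbf w)$ be the product of all assigned operators in the order $<$. We claim that
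\begin{equation}\label{coefficient}
\varphi(y(\mathbf w)) = \prod_G \tau(s_{G,\mathbf w}).
\end{equation}
Both sides factor over the cells. For a single cell, the identity follows from the definition of $\tau$ and (\ref{reverse}). For a double cell on lines of opposite signs, we move all $t_i$ to the right of all $s_i$ and apply (\ref{reverse}). For a double cell on lines of the same sign, one segment entirely precedes the other by Lemma \ref{separate}. The identity then follows from (\ref{reverse}) and the trace property. This proves (\ref{coefficient}).

The order $<$ compares times first. Hence $y(\mathbf w)=y_1(w_1) \cdots y_q(w_q)$, where $y_j(w)$ is the product of the operators assigned to the letters of $w$ written at time $j$. It follows that
$$\Lambda(\fm,c) = (\tr \otimes \varphi)(Z_1 \cdots Z_q), \qquad Z_j = \sum_w a_w \otimes y_j(w),$$
where $w$ runs over the monomials allowed at time $j$. We always have $\|Z_j\| \le K$.

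Suppose that $j$ is ordinary. Then all monomials are allowed, and on each line the sites of time $j$ lie in one segment. If two of these $k$ segments form a double cell, then their lines have opposite signs. Otherwise Lemma \ref{separate} would give a site of $\supp \fm$ between two sites of time $j$, and that site would have time $j$. Hence $y_j$ is unitarily equivalent to a multiple of $\pi_\mu$ for a matching $\mu$ compatible with $\varepsilon$. Thus $\|Z_j\| \le R$.

At most $2|\fm|$ times are not ordinary, so
$$|\Lambda(\fm,c)| \le R^q (K/R)^{2|\fm|}.$$
There are at most $(qkL)^{2n}$ skeletons with $n$ pairs. Each has $d^n$ colourings $c$, and $h(\fm) \ge n/12$ by Proposition \ref{size}. With $C=d(kLK/R)^2$, we conclude from (\ref{expansion}) that
$$\big| \mathbb E \tr \big( P(X^{N,\varepsilon})^q \big) \big| \le R^q \sum_{n=0}^\infty \big( Cq^2N^{-1/12} \big)^n \le 2R^q. \qedhere$$
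\end{proof}

\begin{thm}\label{norm}
Almost surely, we have
$$\limsup_{N \to \infty} \|P(X^{N,\varepsilon})\| \le \|P\|_\varepsilon$$
for all $k$ and $m$, all $\varepsilon \in \{+,-\}^k$ and all $P \in M_m \otimes \mathcal P_k$.
\end{thm}

\begin{proof}
Replacing $P$ by $P^*P$, we may assume that $P$ is self-adjoint. Let $R>\|P\|_\varepsilon$ and $\delta>0$. For large $N$, let $q_N$ be the largest even integer with $2Cq_N^2 \le N^{1/12}$. By Markov's inequality and Proposition \ref{moment},
$$\mathbb P \big( \|P(X^{N,\varepsilon})\| > (1+\delta)R \big) \le 2mN^k (1+\delta)^{-q_N}.$$
The right hand side is summable in $N$. By the Borel--Cantelli lemma, the assertion holds almost surely for the countably many polynomials whose coefficients have entries in $\mathbb Q+i\mathbb Q$. In particular, $\sup_N \|X_i^N\|<\infty$ for each $i$. The assertion for general $P$ follows by approximating its coefficients.
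\end{proof}

\begin{rem}
If all signs are $+$, then $\|P\|_\varepsilon$ is the norm in $M_m \otimes \mathcal S^{\otimes k}$. The upper bound for independent tensor factors in \cite{BeC} is the special case in which different factors use disjoint sets of variables.
\end{rem}

\section{The weak expectation property of tensor powers}

From now on, we fix an outcome for which (\ref{weak}) and Theorem \ref{norm} hold. Let $I=\mathbb N \times \{+,-\}$. We call $n$ the {\em level} of $(n,\pm)$. Given integers $N_1<N_2<\cdots$, we put
$$X_i^{(n,\pm)} = X_i^{N_n,\pm}.$$
For $\boldsymbol\iota=(\iota_1,\ldots,\iota_k) \in I^k$ and $P \in \mathcal P_k$, let $\|P\|_{\boldsymbol\iota}$ be the norm of $P$ evaluated at the tuple $X^{\iota_\alpha}$ in the $\alpha$-th factor. Theorem \ref{norm} controls this norm when all levels are equal. We use exactness to deal with different levels.

\begin{prop}\label{select}
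The sequence $(N_n)$ can be chosen so that
$$\lim_{n \to \infty} \sup \{ \|P\|_{\boldsymbol\iota} : \text{all } \iota_\alpha \text{ have level at least } n \} \le \|P\|_*$$
for all $k$ and all $P \in \mathcal P_k$.
\end{prop}

\begin{proof}
Let $\mathcal B$ be an exact $C^*$-algebra, and let $P$ belong to the algebraic tensor product of $\mathcal B$ and $\mathcal P_l$. The span of the coefficients of $P$ embeds almost completely isometrically in a matrix algebra. Hence Theorem \ref{norm} gives
\begin{equation}\label{exact}
\limsup_{N \to \infty} \|P(X^{N,\varepsilon})\|_{\mathcal B \otimes M_N^{\otimes l}} \le \|P\|_{\mathcal B \otimes \mathcal Q_l} \qquad (\varepsilon \in \{+,-\}^l).
\end{equation}

We extend the definition of $\|P\|_{\boldsymbol\iota}$ to $\boldsymbol\iota \in (I \cup \{\infty\})^k$. If $l'$ entries are equal to $\infty$, we evaluate those factors together in $\mathcal Q_{l'}$, evaluate the other factors at matrices as before, and take the minimal tensor norm. Thus $\|P\|_{(\infty,\ldots,\infty)}=\|P\|_*$.

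Enumerate the polynomials with coefficients in $\mathbb Q+i\mathbb Q$, for all $k$, as $P_1,P_2,\ldots$. Suppose that $N_1,\ldots,N_{n-1}$ have been chosen. We choose $N_n$ so that
\begin{equation}\label{step}
\|P_j\|_{\boldsymbol\iota} \le \|P_j\|_{\boldsymbol\iota'}+2^{-n}
\end{equation}
whenever $j \le n$ and all finite entries of $\boldsymbol\iota$ have level at most $n$. Here $\boldsymbol\iota'$ is obtained from $\boldsymbol\iota$ by replacing the entries of level $n$ by $\infty$.

There are finitely many such conditions, and each holds for all large $N_n$. To see this, suppose that $\boldsymbol\iota$ has $l$ entries of level $n$ and $l'$ infinite entries. Apply (\ref{exact}) with $\mathcal B=M_m \otimes \mathcal Q_{l'}$, where $M_m$ contains the factors of lower level. The norm in $M_m \otimes \mathcal Q_{l'} \otimes \mathcal Q_l$ is at most the norm in $M_m \otimes \mathcal Q_{l'+l}$, because a union of matchings of disjoint sets is a matching.

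Now let $\boldsymbol\iota \in I^k$ have all levels at least $n \ge j$. Applying (\ref{step}) to its levels in decreasing order, we obtain
$$\|P_j\|_{\boldsymbol\iota} \le \|P_j\|_*+2^{1-n}.$$
The general case follows because the matrices $X_i^\iota$ are uniformly bounded.
\end{proof}

We fix such a sequence. Let $H_\iota=\mathbb C^{N_n}$ for $\iota=(n,\pm)$, let $H=\bigoplus_{\iota \in I} H_\iota$, and let $z_\iota$ be the projection onto $H_\iota$. We define $\mathcal A \subset B(H)$ as the unital $C^*$-algebra generated by the operators
$$Y_i=\bigoplus_{\iota \in I} X_i^\iota \qquad (1 \le i \le d)$$
and the matrix algebras $B(H_\iota)$, $\iota \in I$. Each $z_\iota$ is a central projection of $\mathcal A$. We regard $\mathcal A^{\otimes k}$ as a subalgebra of $B(H^{\otimes k})$. We denote the copy of $z_\iota$ in the $\alpha$-th factor by $z_\iota^{(\alpha)}$, and the value of $P \in \mathcal P_k$ at the operators $Y_i$ by $P(Y)$.

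\begin{prop}\label{compress}
Let $\mu$ be a matching of $\{1,\ldots,k\}$ with $g$ pairs and $f$ singletons. There is a unital completely positive map
$$\Psi : B(H^{\otimes k}) \to B(\mathcal F^{\otimes g}) \,\bar\otimes\, \mathcal M^{\bar\otimes f}$$
such that $\Psi(P(Y))=\pi_\mu(P)$ for all $P \in \mathcal P_k$ and $\Psi(z_\iota^{(\alpha)})=0$ for all $\iota$ and $\alpha$.
\end{prop}

\begin{proof}
Put $\varepsilon_\alpha=-$ if $\alpha$ is the larger element of a pair of $\mu$, and $\varepsilon_\alpha=+$ otherwise. For each $n$, we compress $B(H^{\otimes k})$ to the subspace $\bigotimes_\alpha H_{(n,\varepsilon_\alpha)}$ and obtain $M_{N_n}^{\otimes k}$. We represent this algebra on the tensor product $\mathcal H_n$ of copies of $L^2(M_{N_n},\tr)$, one for each block of $\mu$. A factor of sign $+$ acts on the copy of its block by left multiplication. A factor of sign $-$ acts by right multiplication with the transposed matrix. Thus $Y_i$ in the $\alpha$-th factor acts by left or right multiplication with $X_i^{N_n}$, according to the sign $\varepsilon_\alpha$.

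Let $\mathcal H_\omega$ be the ultraproduct of the Hilbert spaces $\mathcal H_n$ along a free ultrafilter. The above maps induce a unital completely positive map $\Theta : B(H^{\otimes k}) \to B(\mathcal H_\omega)$, which annihilates every $z_\iota^{(\alpha)}$. By (\ref{weak}), the formula
$$U \Big( \bigotimes_{b \in \mu} p_b(s_1,\ldots,s_d)\Omega \Big) = \Big( \bigotimes_{b \in \mu} p_b(X^{N_n}) \Big)_n \qquad (p_b \in \mathcal P_1)$$
defines an isometry $U : \mathcal F^{\otimes (g+f)} \to \mathcal H_\omega$. On each block, $U$ intertwines $s_i$ and $t_i$ with left and right multiplication by $(X_i^{N_n})_n$. Put $\Psi=U^*\Theta(\,\cdot\,)U$. Then $\Psi(P(Y))=\pi_\mu(P)$.

On a singleton block, right multiplication by $(X_i^{N_n})_n$ is self-adjoint and commutes with the range of $\Theta$. Hence the range of $\Psi$ commutes with the operators $t_i$ on that block. These generate $\mathcal M'$, so the range of $\Psi$ lies in the stated algebra.
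\end{proof}

In the last step of the following proof, we pass from $\mathcal M$ to an arbitrary representation of $\mathcal S$ by finite rank maps. This argument is used in \cite{O2} for the reduced $C^*$-algebras of weakly amenable groups.

\begin{thm}\label{main}
The unital separable $C^*$-algebra $\mathcal A$ satisfies the following:
\begin{enumerate}
\item[(i)] $\mathcal A$ is not nuclear;
\item[(ii)] $\mathcal A$ is isomorphic to $\mathcal A^{\rm op}$;
\item[(iii)] the minimal tensor power $\mathcal A^{\otimes k}$ has the WEP for every $k$, that is,
$$\mathcal A^{\otimes k} \otimes_{\min} C^*(\mathbb F_\infty) = \mathcal A^{\otimes k} \otimes_{\max} C^*(\mathbb F_\infty).$$
\end{enumerate}
\end{thm}

\begin{proof}
(i) By (\ref{weak}), the normalized traces on the summands $H_{(n,+)}$ converge to a tracial state on $\mathcal A$. Its GNS representation generates $\mathcal M \simeq L(\mathbb F_d)$, which is not injective.

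(ii) Transpose every block and interchange the blocks $(n,+)$ and $(n,-)$. This $*$-anti-automorphism of $\prod_\iota B(H_\iota)$ fixes each $Y_i$ and permutes the algebras $B(H_\iota)$. Hence it maps $\mathcal A$ onto itself.

(iii) We verify the hypothesis of Lemma \ref{criterion} for $\mathcal A^{\otimes k} \subset B(H^{\otimes k})$ by induction on $k$. The case $k=0$ is trivial. Let $\pi$ be a factor representation of $\mathcal A^{\otimes k}$. Each $\pi(z_\iota^{(\alpha)})$ is $0$ or $1$.

Suppose first that $\pi(z_\iota^{(\alpha)})=1$ for some $\iota$ and $\alpha$, say $\alpha=1$. Then $\pi$ factors through $B(H_\iota) \otimes \mathcal A^{\otimes (k-1)}$, where it has the form $\id \otimes \pi'$ for a factor representation $\pi'$ of $\mathcal A^{\otimes (k-1)}$. Let $\Phi'$ be the extension of $\pi'$ given by the induction hypothesis. The compression to $H_\iota \otimes H^{\otimes (k-1)}$, followed by $\id \otimes \Phi'$, is the required extension of $\pi$.

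Suppose now that $\pi(z_\iota^{(\alpha)})=0$ for all $\iota$ and $\alpha$. Let $e_n \in \mathcal A$ be the projection onto the summands of level at least $n$. Then $\pi(e_n^{\otimes k})=1$, and Proposition \ref{select} gives
$$\|\pi(P(Y))\| \le \lim_{n \to \infty} \|P(Y)e_n^{\otimes k}\| \le \|P\|_* \qquad (P \in \mathcal P_k).$$
Hence $P \mapsto \pi(P(Y))$ extends to a representation $\rho$ of $\mathcal Q_k$. It has the same range as $\pi$, so it is a factor representation and its kernel is a prime ideal. The kernels of the finitely many representations $\pi_\mu$ of $\mathcal Q_k$ have zero intersection. Therefore $\rho$ factors through
$$\pi_\mu(\mathcal Q_k)=\mathcal C^{\otimes g} \otimes \mathcal S^{\otimes f}$$
for some matching $\mu$. We choose $\mu$ with the least possible number $g$ of pairs, and we regard $\rho$ as a representation of this tensor product.

We claim that $\rho$ does not vanish on $\mathcal C \cap \mathcal K$ in any of the first $g$ factors. Suppose that it does in one of them, and let $\mathcal B$ be the tensor product of the other factors. Since $\mathcal B$ is exact, $\rho$ factors through $(\mathcal C/(\mathcal C \cap \mathcal K)) \otimes \mathcal B$. By Lemma \ref{AO}, this is a quotient of $\mathcal S \otimes \mathcal S \otimes \mathcal B$ by a map which respects the generators. We could thus split a pair of $\mu$ into two singletons, contrary to the choice of $\mu$.

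Since $\mathcal C$ is irreducible, it contains $\mathcal K$ as soon as $\mathcal C \cap \mathcal K \ne 0$. The restriction of $\rho$ to each copy of $\mathcal C$ is a factor representation which does not vanish on $\mathcal K$. It is therefore a multiple of the identity representation. Up to unitary equivalence, we obtain
$$\rho=\id_{\mathcal C^{\otimes g}} \otimes\, \sigma, \qquad \pi(\mathcal A^{\otimes k})'' = B(\mathcal F^{\otimes g}) \,\bar\otimes\, \sigma(\mathcal S^{\otimes f})''$$
for a representation $\sigma$ of $\mathcal S^{\otimes f}$.

Let $\Psi$ be the map of Proposition \ref{compress}, and let $T_n$ be the maps of Lemma \ref{multiplier}. Since $T_n$ is normal and has finite rank, we can define
$$\Phi_n = \big( \id \otimes (\sigma \circ T_n^{\otimes f}) \big) \circ \Psi : B(H^{\otimes k}) \to \pi(\mathcal A^{\otimes k})''.$$
These maps are unital, and $\|\Phi_n\|_{cb} \le \|T_n\|_{cb}^f \to 1$. Let $\Phi$ be a cluster point of $(\Phi_n)$ in the point-weak$^*$ topology. It is a unital complete contraction, so it is completely positive. For $P \in \mathcal P_k$, we have
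$$\Phi(P(Y)) = (\id \otimes \sigma)(\pi_\mu(P)) = \pi(P(Y)).$$
Moreover, $\Phi(z_\iota^{(\alpha)})=0$ for all $\iota$ and $\alpha$. By the Schwarz inequality, $\Phi$ vanishes on the ideal of $\mathcal A^{\otimes k}$ generated by these central projections, as does $\pi$. This ideal and the elements $P(Y)$ span a dense subspace of $\mathcal A^{\otimes k}$. Hence $\Phi$ extends $\pi$.
\end{proof}

To make the example simple, we use Dadarlat's inductive limit construction for residually finite dimensional $C^*$-algebras \cite{D}.

\begin{cor}\label{simple}
There is a simple unital separable non-nuclear $C^*$-algebra $\mathcal D$ with the WEP such that
$$\mathcal D \simeq \mathcal D^{\rm op} \simeq \mathcal D \otimes_{\min} \mathcal D.$$
\end{cor}

\begin{proof}
We define matrix algebras $\mathcal B_j$ over $\mathcal A$, starting from $\mathcal B_1=\mathcal A$. Let $\sigma_j : \mathcal B_j \to M_{m_j}$ be the representation which restricts each entry to the summands of level at most $j$. Put $\mathcal B_{j+1}=M_{1+m_j}(\mathcal B_j)$, and embed $\mathcal B_j$ in it by
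$$b \mapsto b \oplus (\sigma_j(b) \otimes 1_{\mathcal B_j}).$$
Let $\mathcal B$ be the inductive limit.

A non-zero closed ideal of $\mathcal B$ contains a non-zero element $b$ of some $\mathcal B_i$. The image of $b$ in $\mathcal B_j$ has $b$ as a corner, so it is not annihilated by $\sigma_j$ when $j$ is large. Its image in $\mathcal B_{j+1}$ then has a non-zero scalar matrix as a corner, and hence generates $\mathcal B_{j+1}$ as an ideal. Thus $\mathcal B$ is simple.

Let $\mathcal D$ be the minimal tensor product of countably infinitely many copies of $\mathcal B \otimes \mathcal B^{\rm op}$. It is unital and separable, and it is isomorphic to $\mathcal D^{\rm op}$ and to $\mathcal D \otimes \mathcal D$. It is simple because simplicity passes to minimal tensor products and inductive limits. Furthermore, $\mathcal D$ is the closure of the increasing union of the algebras
$$(\mathcal B_j \otimes \mathcal B_j^{\rm op})^{\otimes j}.$$
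By Theorem \ref{main}, each of these is a matrix algebra over $\mathcal A^{\otimes 2j}$ and has the WEP. Hence $\mathcal D$ has the WEP. Finally, $\mathcal A$ has the WEP and is not nuclear, so it is not exact. Since $\mathcal D$ contains $\mathcal A$, it is not nuclear.
\end{proof}

\begin{rem}
No algebra as in Corollary \ref{simple} can be exact, and by \cite[Theorem D]{R} none can have the LLP. Our results concern the minimal tensor product only. They do not decide whether the maximal tensor product of two non-nuclear $C^*$-algebras can have the WEP.
\end{rem}

\end{document}
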